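\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\Av}{\mathbf{E}}

\begin{document}

\title[Series of arithmetic functions in Pisot bases]
{Linear independence of series of arithmetic functions in Pisot bases
and the reciprocal sums of Fibonacci and Lucas numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

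\begin{abstract}
Let $\alpha$ be a Pisot number. We determine all linear relations over $\Q(\alpha)$
among the numbers $\sum f(n)\alpha^{-n}$, where $f$ runs through a class of arithmetic
functions which contains the periodic functions, the divisor functions, $\mu$, $\lambda$
and $\omega$, and is closed under sums, products and Dirichlet convolution.
Such a number lies in $\Q(\alpha)$ only if $f$ is eventually periodic. In particular,
\[
1,\qquad \sum_{n=1}^{\infty}\frac1{F_n},\qquad \sum_{n=1}^{\infty}\frac1{L_n}
\]
are linearly independent over $\Q(\sqrt5)$, which settles a problem raised by Duverney,
Suzuki and Tachiya. We also find all linear relations among the corresponding sums over
residue classes.
\end{abstract}

\maketitle

\section{Introduction and results}\label{sec:1}

In all that follows, $\alpha$ is an algebraic integer with $|\alpha|>1$ such that each
conjugate of $\alpha$ different from $\alpha$ and $\overline{\alpha}$ has modulus less
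than $1$. This includes the rational integers of modulus at least $2$, the Pisot numbers
and the complex Pisot numbers. Put $K:=\Q(\alpha)$. The letter $p$ denotes a prime.

We call $f:\N\to K$ \emph{admissible} if $f=\Lambda\circ\ff$, where $B$ is a commutative
ring which is free of finite rank over $\Z$, the map $\Lambda:B\to K$ is $\Z$-linear, and
$\ff:\N\to B$ is a multiplicative function with the following two properties.
\begin{enumerate}
\item[$(H_1)$] For some integer $q\ge2$, the value $\ff(p^k)$ depends only on $k$ and on
$p \bmod q$.
\item[$(H_2)$] For some constant $C$, the coordinates of $\ff(p^k)$ in a basis of $B$ are
$O(k^C)$.
\end{enumerate}

\begin{example}\label{exa:1}
With $B=\Z$ we obtain the divisor functions $\tau=\tau_2,\tau_3,\dots$, the M\"obius
function $\mu$, the Liouville function $\lambda$, and the indicator function of the $k$th
powers. An additive function $g:\N\to\Z$ satisfying $(H_1)$ and $(H_2)$, such as the number
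$\omega(n)$ of distinct prime factors of $n$, is obtained from $B=\Z[X]/(X^2)$ and
$\ff=1+gX$. Every function of period $q$ is obtained from the monoid ring of
$(\Z/q\Z,\times)$, with $\ff(n)$ the class of $n$.
\end{example}

\begin{example}\label{exa:2}
The ring $B_1\times B_2$ shows that the admissible functions form a vector space over $K$.
The ring $B_1\otimes B_2$ shows that this space is closed under pointwise products and
under Dirichlet convolution $*$. For instance, the indicator function of the $k$th powers
of primes is admissible, since it is the convolution of $\mu$ with the additive function
$\#\{p: p^k\mid n\}$.
\end{example}

Following Chowla \cite{Cho}, Erd\H{o}s \cite{Erd} proved that $\sum\tau(n)\alpha^{-n}$ is
irrational for integers $\alpha\ge2$. He made a long run of coefficients divisible by high
powers of the base. Luca and Tachiya \cite{LT1,LT2} and Duverney and Tachiya \cite{DT}
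developed this argument into linear independence theorems in integer bases. Recently, Tao
and Ter\"av\"ainen \cite{TT} proved the irrationality of $\sum\omega(n)2^{-n}$.

When $\alpha$ is a unit, as it is for the Fibonacci numbers, divisibility by the base
carries no information. Duverney, Suzuki and Tachiya \cite{DST} replaced it by prescribing
the coefficients exactly on a long interval. They could do so for Lambert series over
pairwise coprime odd integers with a convergent sum of reciprocals. Kaneko, Suzuki and
Tachiya \cite{KST} gave criteria for series with sparse support, and Tachiya \cite{Tac}
treated Lambert series with coefficients of period two. The following theorem decides the
question for all admissible functions.

\begin{thm}\label{thm:1}
Let $f_1,\dots,f_r$ be admissible. The numbers
\[
1,\qquad \sum_{n=1}^{\infty}\frac{f_1(n)}{\alpha^n},\qquad\dots,\qquad
\sum_{n=1}^{\infty}\frac{f_r(n)}{\alpha^n}
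\]
are linearly dependent over $\Q(\alpha)$ if and only if some nontrivial
$\Q(\alpha)$-linear combination of $f_1,\dots,f_r$ is eventually periodic.
\end{thm}

The condition in the theorem is easy to test. A function with eventual period $N$ is
constant on the integers
\[
n_{r,j}:=(p_1p_2\cdots p_r)^j\qquad(r,j\ge1),
\]
where $p_1,p_2,\dots$ are distinct large primes congruent to $1$ modulo $4N$. At $n_{r,3}$
the functions $\mu$, $\lambda$, $\tau_{k+1}$, $\omega^k$ take the values $0$, $(-1)^r$,
$\binom{k+3}{3}^r$, $r^k$, respectively, while $\mu(n_{r,1})=(-1)^r$. This gives our first
application.

\begin{cor}\label{cor:1}
The numbers
\[
1,\quad \sum_{n=1}^{\infty}\frac{\mu(n)}{\alpha^n},\quad
\sum_{n=1}^{\infty}\frac{\lambda(n)}{\alpha^n},\quad
\sum_{n=1}^{\infty}\frac{\tau_{k+1}(n)}{\alpha^n},\quad
\sum_{n=1}^{\infty}\frac{\omega(n)^k}{\alpha^n}\qquad(k=1,2,\dots)
\]
are linearly independent over $\Q(\alpha)$.
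\end{cor}

Next, put $\beta:=\pm\alpha^{-1}$ and consider the Lucas sequences
\[
U_n:=\frac{\alpha^n-\beta^n}{\alpha-\beta},\qquad V_n:=\alpha^n+\beta^n .
\]
Let $\chi_0$ and $\chi_4$ be the principal and the nonprincipal character modulo $4$. For
bounded functions $u,v:\N\to K$, expansion into geometric series gives
\begin{equation}\label{lambert}
\sum_{n=1}^{\infty}\left(\frac{u(n)}{(\alpha-\beta)U_n}+\frac{v(n)}{V_n}\right)
=\sum_{n=1}^{\infty}\frac{f(n)}{\alpha^n},\qquad f:=a*\chi_0+b*\chi_4 .
\end{equation}
Here $(a(n),b(n))$ is $(u(n),v(n))$ if $(\alpha\beta)^n=1$, and is $(v(n),u(n))$
otherwise. If $u$ and $v$ are admissible, then so is $f$.

\begin{cor}\label{cor:2}
The numbers
\[
1,\quad \sum_{n=1}^{\infty}\frac1{U_{n^k}},\quad \sum_{n=1}^{\infty}\frac1{V_{n^k}},\quad
\sum_{p}\frac1{U_{p^k}},\quad \sum_{p}\frac1{V_{p^k}}\qquad(k=1,2,\dots)
\]
are linearly independent over $\Q(\alpha)$.
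\end{cor}

To see this, let $g$ be a linear combination of the indicator functions of the $k$th powers
and of the $k$th powers of primes, with coefficients $c_k$ and $c_k'$. Then
\[
(g*1)(n_{r,j})=\sum_k c_k\bigl(1+\lfloor j/k\rfloor\bigr)^r+r\sum_{k\le j}c_k' .
\]
This is independent of $r$ for every $j$ only if all $c_k$ and $c_k'$ vanish. A linear
relation makes the function $f$ in \eqref{lambert} eventually periodic, and on the odd
integers $a$ and $b$ are of the same form as $g$. From $f(n_{r,j})=((a+b)*1)(n_{r,j})$ we
get $b=-a$ on the odd integers. Then $f(3n_{r,j})=2(a*1)(n_{r,j})$, so the relation is
trivial.

\begin{cor}\label{cor:3}
Let $N\ge1$. If $4\nmid N$, then the $2N+1$ numbers
\[
1,\qquad \sum_{n\equiv r\ (\mathrm{mod}\ N)}\frac1{U_n},\qquad
\sum_{n\equiv r\ (\mathrm{mod}\ N)}\frac1{V_n}\qquad(r=1,\dots,N)
\]
are linearly independent over $\Q(\alpha)$. If $4\mid N$, then a basis of the linear
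relations among them is given by the classical identity
\[
\sum_{n=1}^{\infty}\frac{\chi_4(n)z^n}{1-z^{2n}}
=\sum_{n=1}^{\infty}\frac{\chi_0(n)z^n}{1+z^{2n}}
\]
at the points $z=\alpha^{-d}$ with $4d\mid N$.
\end{cor}

Here $a$ and $b$ have period $N':=\operatorname{lcm}(2,N)$, so that $f(nn_{r,1})=2^rf(n)$
when the $p_i$ do not divide $n$. By Theorem~\ref{thm:1}, a relation therefore forces
$f=0$. Write $a=\sum_\psi A_\psi*\psi$ and $b=\sum_\psi B_\psi*\psi$. The sums are over the
primitive characters $\psi$ whose conductor $N_\psi$ divides $N'$, and $A_\psi$, $B_\psi$
are supported on the divisors of $N'/N_\psi$. Write also $\chi_0=\delta*1$, with $\delta$
supported on $\{1,2\}$. Then
\[
\sum_\psi A_\psi*\delta*(\psi*1)+\sum_\psi B_\psi*(\psi*\chi_4)=0 .
\]
If the argument $n$ is replaced by $nm$, with $m$ squarefree and prime to $2nN$, a term
containing $\psi*\psi'$ is multiplied by $\prod_{p\mid m}(\psi(p)+\psi'(p))$. For distinct
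unordered pairs $\{\psi,\psi'\}$ these products are distinct characters of the free abelian
monoid on $(\Z/4N\Z)^\times$. Hence they are linearly independent. The only pair which can
occur twice is $\{1,\chi_4\}$. Since convolution has no zero divisors, it follows that
$a=A*\chi_4$ and $b=-A*\chi_0$, where $A$ is supported on the integers $d$ with $4d\mid N$.
Conversely, each such $A$ gives $f=0$. This proves Corollary~\ref{cor:3}.

\begin{example}\label{exa:FL}
For $\alpha=(1+\sqrt5)/2$ and $\beta=-\alpha^{-1}$, the numbers $U_n$ and $V_n$ are the
Fibonacci and Lucas numbers $F_n$ and $L_n$. Andr\'e-Jeannin \cite{And} proved that
$\sum1/F_n$ is irrational, and Bundschuh and V\"a\"an\"anen \cite{BV} that it is not in
$\Q(\sqrt5)$. The linear independence of $1$, $\sum1/F_n$, $\sum1/L_n$ is recorded as an
open problem in \cite[Remark~1.1]{DST}. The same paper leaves open the irrationality of the
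two sums over primes. By Corollary~\ref{cor:2}, the five numbers
\[
1,\qquad\sum_{n=1}^{\infty}\frac1{F_n},\qquad\sum_{n=1}^{\infty}\frac1{L_n},\qquad
\sum_p\frac1{F_p},\qquad\sum_p\frac1{L_p}
\]
are linearly independent over $\Q(\sqrt5)$. By Corollary~\ref{cor:3}, the only relation
among $1$ and the eight sums over residue classes modulo $4$ is, up to a factor,
$\sum\chi_0(n)/F_n=\sqrt5\,\sum\chi_4(n)/L_n$.
\end{example}

\begin{remark}
Condition $(H_1)$ cannot simply be dropped. By Zhang's theorem \cite{Zha}, there are
$h\ge1$ and an infinite set $\mathcal P$ of primes such that $\mathcal P+h$ also consists
of primes. The indicator functions of these two sets are convolutions of $\mu$ with
additive functions satisfying $(H_2)$, and the ratio of their series is $\alpha^h$. Our
method does not reach coefficients of polynomial growth, such as Euler's function
$\varphi(n)$, and it does not prove transcendence.
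\end{remark}

The plan is as follows. Suppose that $\sum f(n)\alpha^{-n}\in K$. In Section~\ref{sec:2} we
combine the tails of this series at many points $x/d$. This gives an algebraic integer
which is a linear form, with exponentially small weights, in values of $f$. We use it to
show that $f(n)$ can neither grow nor oscillate with the number of prime factors of $n$.
In Section~\ref{sec:3} we deduce that $f$ is eventually periodic.

The idea of comparing dilated tails is due to Tao and Ter\"av\"ainen \cite{TT}, who cancel
terms by an alternating sum over a cube. We use instead a set of smooth dilations which
grows little under multiplication, and find the combination by the box principle.
Prescribing prime factors by congruences goes back to \cite{Cho,Erd}. Controlling the
conjugates through the coefficients to the left of the cut follows \cite{DST}.

\section{Some relations among the coefficients $f(n)$}\label{sec:2}

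Fix an admissible function $f=\Lambda\circ\ff$ such that
$\xi:=\sum_{n\ge1}f(n)\alpha^{-n}$ lies in $K$. Let $\OO$ be the ring of integers of $K$.
After multiplying $f$ by a positive integer, we have $\Lambda(B)\subset\OO$ and
$\xi\in\OO$. Constants may depend on $f$ and $\alpha$, and the value of $C$ may change from
line to line. By $(H_2)$, the coordinates of $\ff(n)$ are $O(\tau(n)^C)$.

We regard $\OO$ as a lattice in $K_\R:=K\otimes\R$ and put $\|y\|:=\max_\sigma|y^\sigma|$,
where $\sigma$ runs through the embeddings of $K$ into $\C$. Taking norms, we see that
\begin{equation}\label{liouville}
\|y\|\ge1\quad\text{and}\quad |y^\sigma|\ge\|y\|^{-[K:\Q]}\qquad(0\ne y\in\OO).
\end{equation}
For $h\in\Z$, define $G(h)\in K_\R$ by
\[
G(h)^\sigma:=
\begin{cases}
(\alpha^\sigma)^{-h}&\text{if }|\alpha^\sigma|>1\text{ and }h\ge1,\\
-(\alpha^\sigma)^{-h}&\text{if }|\alpha^\sigma|<1\text{ and }h\le0,\\
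0&\text{otherwise.}
\end{cases}
\]
Then $\|G(h)\|\le\theta^{|h|}$ for some constant $\theta<1$. Put $f(0):=-\xi$, and
$f(n):=0$ for $n<0$. We have
\begin{equation}\label{tail}
R(n):=\sum_{h\in\Z}G(h)f(n+h)=-\sum_{m=0}^{n}f(m)\alpha^{n-m}\in\OO\qquad(n\ge0).
\end{equation}
At the embeddings with $|\alpha^\sigma|<1$ this is the definition of $G$. At the identity
and its complex conjugate it follows from $\sum_{m\ge0}f(m)\alpha^{-m}=0$.

Let $M$ be the additive subgroup of $B$ generated by the values of $\ff$. It is generated
by $\ff(1),\dots,\ff(s_*)$ for some $s_*$. Write $\ff(h)=\sum_{s\le s_*}g_s(h)\ff(s)$ with
$g_s(h)\in\Z$. Then
\begin{equation}\label{rank}
f(hm)=\sum_{s\le s_*}g_s(h)f(sm)\qquad\text{whenever }\gcd(m,h\cdot s_*!)=1 .
\end{equation}

\subsection{A linear form with small weights}\label{subsec:form}

Let $S$ be a sufficiently large integer. All constants are independent of $S$. An integer
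is \emph{$S$-smooth} if it has no prime factor greater than $S$.

\begin{lemma}\label{lem:smooth}
There are nonempty sets $\DD\subset\DD'$ of $S$-smooth integers in $[1,e^S]$ such that
$dh\in\DD'$ for all $d\in\DD$ and $1\le h\le S$, and
\[
|\DD'|\ll|\DD|\le e^{O(S/\log S)} .
\]
\end{lemma}

\begin{proof}
Let $\DD_k$ be the set of $S$-smooth integers in $[1,S^k]$, and put
$k_0:=\lfloor S/\log S\rfloor$. By Rankin's trick,
\[
|\DD_{k_0}|\le e^{S/\log S}\prod_{p\le S}\bigl(1-p^{-1/\log S}\bigr)^{-1}=e^{O(S/\log S)} ,
\]
because the factors with $p\ge\sqrt S$ are less than $3$ and the others are $O(\log S)$.
Since $|\DD_0|=1$, one of the ratios $|\DD_{k+1}|/|\DD_k|$ with $k<k_0$ is $O(1)$. Take
$\DD:=\DD_k$ and $\DD':=\DD_{k+1}$.
\end{proof}

For a positive integer $u$, put
\[
W:=\prod_{p\le S}p^{4S},\qquad x=x(u):=W(Wu+1).
\]
Then $\log W\ll S^2$, and $p^{2S}$ divides $x/m$ for all $m\in\DD'$ and $p\le S$.

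\begin{lemma}\label{lem:form}
There are elements $Q_d\in\OO$ $(d\in\DD)$, not all zero, and elements $w_{m,s}\in K_\R$
$(m\in\DD'\cup\{0\},\ s\le s_*)$ such that, for every $u\ge1$,
\begin{align*}
\Sigma(u):={}&\sum_{s\le s_*}w_{0,s}\,f\Bigl(\frac{sx}{W}\Bigr)
+\sum_{m\in\DD'}\sum_{s\le s_*}w_{m,s}\,f\Bigl(s\Bigl(\frac xm+1\Bigr)\Bigr)\\
&+\sum_{d\in\DD}\ \sum_{h\notin[0,S]}Q_d\,G(h)\,f\Bigl(\frac xd+h\Bigr)
\end{align*}
belongs to $\OO$. Moreover $\|Q_d\|\le e^{CS}$ and, for some constant $c_0>0$,
\begin{equation}\label{small}
\sum_{m,s}\|w_{m,s}\|+\sum_{d\in\DD}\ \sum_{h\notin[0,S]}|h|^7\,\|Q_dG(h)\|\le e^{-c_0S}.
\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $D$ with $|\alpha|^D\ge2$. Let $\mathcal J$ be the set of multiples of $D$
in $[S/3,2S/3]$. For an array of integers
$\epsilon=(\epsilon_{d,j})_{d\in\DD,\,j\in\mathcal J}$, put
\[
Q_d:=\sum_{j}\epsilon_{d,j}\alpha^j,\qquad H_d(h):=\sum_j\epsilon_{d,j}G(h-j).
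\]
Then $H_d(h)=Q_dG(h)$ for $h\notin[0,S]$. By \eqref{tail},
\begin{equation}\label{comb}
\sum_{d\in\DD}\sum_{h\in\Z}H_d(h)f(x/d+h)=\sum_{d,j}\epsilon_{d,j}R(x/d+j)\in\OO .
\end{equation}
We have $x/d=(W/d)(x/W)$, and $x/d+h=h(x/(dh)+1)$ for $1\le h\le S$. In both products the
first factor is $S$-smooth and the second is prime to $W$. By \eqref{rank}, the left-hand
side of \eqref{comb} therefore has the shape of $\Sigma(u)$, with weights
\[
\widetilde w_{0,s}:=\sum_{d\in\DD}g_s(W/d)H_d(0),\qquad
\widetilde w_{m,s}:=\sum_{\substack{d\in\DD,\ 1\le h\le S\\ dh=m}}g_s(h)H_d(h).
\]
These weights are linear in $\epsilon$ and independent of $u$. Since $f$ takes its values
in $\OO$, we may change them by elements of $\OO$.

Let $c>0$. There are $O(|\DD|)$ weights by Lemma~\ref{lem:smooth}. For large $S$, the
corresponding power of the torus $K_\R/\OO$ can thus be covered by $\exp(O(cS|\DD|))$ sets
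of diameter at most $e^{-cS}$ in the maximum norm. The implied constant does not depend on
$c$. The number of arrays with entries $0$ and $1$ is $2^{|\DD||\mathcal J|}$, and
$|\mathcal J|\gg S$. So if $c$ is a small constant, the weights of two different arrays lie
in the same set.

Let $\epsilon$ be the difference of these two arrays. Then each $\widetilde w_{m,s}$ is
congruent modulo $\OO$ to some $w_{m,s}$ with $\|w_{m,s}\|\le e^{-cS}$. The entries of
$\epsilon$ are $0$ or $\pm1$, they are not all zero, and $|\alpha|^D\ge2$. Hence some $Q_d$
is nonzero, and $\|Q_d\|\le e^{CS}$ for all $d$. Finally,
$\|H_d(h)\|\le S\theta^{\max(S,|h|)/3}$ for $h\notin[0,S]$. As $|\DD'|=e^{o(S)}$, this
proves \eqref{small}.
\end{proof}

The arguments of $f$ in $\Sigma(u)$ are linear polynomials in $u$. We next single out one
class of proportional polynomials whose total weight is not too small.

\begin{lemma}\label{lem:visible}
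Fix an embedding $\sigma$, an integer $a$ prime to $q$, and a nonzero function
$\psi:\N\to\C$ with $\psi(s)\ll s$. For large $S$ there is a polynomial
$\ell(u)=x/m_*+t_0$ with the following properties, in which the constants may depend
on $\psi$.
\begin{enumerate}
\item[(i)] The integer $m_*\ll e^S$ is $S$-smooth, $|t_0|$ is a prime with $S<|t_0|\ll S$,
and the coefficients of $\ell$ are coprime integers. Every value $\ell(u)$ is prime to $W$
and congruent to $a$ modulo $q$.
\item[(ii)] We have
\[
\Sigma(u)=\sum_{s}\gamma_s\,f(s\ell(u))+\Sigma^*(u),
\]
where $\Sigma^*(u)$ consists of the terms of $\Sigma(u)$ whose arguments are not
proportional to $\ell$. The sum is over finitely many $S$-smooth integers $s$, and the
weights $\gamma_s\in K_\R$ satisfy, for some constant $C_0>0$,
\begin{equation}\label{visible}
\sum_s s\|\gamma_s\|\le e^{-c_0S},\qquad
\Bigl|\sum_s\gamma_s^\sigma\psi(s)\Bigr|\ge e^{-C_0S}.
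\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $s_0$ with $\psi(s_0)\ne0$. Let $d_0$ be the largest $d$ with $Q_d\ne0$, and put
$m_*:=d_0s_0$. Let $C_1$ be a large constant. Choose $t_0\equiv a\pmod q$ such that $|t_0|$
is a prime in $[C_1S,2C_1S]$, with $t_0>0$ if $|\alpha^\sigma|>1$ and $t_0<0$ otherwise.
Since $W/m_*$ is divisible by $q$ and by every $p\le S$, we have (i).

The polynomials $x/W$ and $x/m+1$ $(m\in\DD')$ are not proportional to $\ell$. The
polynomial $x/d+h$ is proportional to $\ell$ exactly when $dh=m_*t_0$. In that case
$s:=m_*/d$ is an integer, $h=st_0$, and $x/d+h=s\ell$. Thus
$\gamma_s=Q_{m_*/s}G(st_0)$, and the first inequality in \eqref{visible} follows
from \eqref{small}.

By the choice of $d_0$, we have $\gamma_s=0$ for $s<s_0$. Also
$|G(st_0)^\sigma|=\theta_\sigma^{s|t_0|}$ for a constant $0<\theta_\sigma<1$, and
$|Q_{d_0}^\sigma|\ge e^{-CS}$ by \eqref{liouville}. Hence the term $s=s_0$ of
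$\sum\gamma_s^\sigma\psi(s)$ has modulus $\gg e^{-CS}\theta_\sigma^{s_0|t_0|}$. The other
terms contribute $O(e^{CS}\theta_\sigma^{(s_0+1)|t_0|})$. Here $C$ does not depend on
$C_1$, so the second inequality follows when $C_1$ is large.
\end{proof}

Let $\kappa(n)$ be the product of the prime powers $p^k\parallel n$ for which $p\mid q$ or
$k\ge2$. Thus $n/\kappa(n)$ is squarefree and prime to $q\kappa(n)$. Let $\EE$ be the set
of values of $\kappa$. The series $\sum_{\delta\in\EE}\delta^{-s}$ converges for $s>1/2$.
Put
\[
\Theta_1(n):=\tau(n),\qquad\Theta_2(n):=\tau(\kappa(n))(1+\omega(n)),\qquad
\Theta_3(n):=\tau(\kappa(n)).
\]
For a large integer $V$, put $\LL_1:=\log V$, $\LL_2:=\log\log V$ and $\LL_3:=1$. We write
$\Av_V$ for the average over the integers $v\in(V,2V]$.

\begin{lemma}\label{lem:moment}
Let $i\in\{1,2,3\}$. Let $F:\Z\to[0,\infty)$ be bounded for $n\le0$ and satisfy
$F(n)\ll\Theta_i(n)^C$ for $n\ge1$. Then, for all integers $k\ge1$, $1\le A\le V$ and $A'$,
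\[
\Av_V F(Av+A')^k\ll_k\bigl(\gcd(A,A')+|A'|/V\bigr)^k\LL_i^{O_k(1)} .
\]
\end{lemma}

\begin{proof}
If $|A'|\ge V^2$, use $F(n)\ll1+|n|^{1/2}$. Otherwise, note that
$\Theta_i(gn)^C\ll g\,\Theta_i(n)^C$ for all $g,n\ge1$. It is therefore enough to bound
each fixed moment of $\Theta_i(n)$ by $O(\LL_i^{O(1)})$, when $n\le3V^2$ runs through the
positive values of a linear polynomial with coprime coefficients. Each $\delta\le V$
divides $n$ for a proportion at most $2/\delta$ of the $v$.

For $\tau$, the bound follows from the inequality
$\tau(n)^k\ll_k\sum_{\delta\mid n,\ \delta\le n^{1/3}}\tau(\delta)^{3k}$ of
Landreau \cite{Lan}. For $\omega$, expand the $k$th power of
$\omega(n)\le O_k(1)+\#\{p\mid n:p\le V^{1/k}\}$. For $\tau(\kappa(n))$, use
\begin{equation}\label{core}
\tau(\kappa(n))^k\ll_{k,C}
\sum_{\substack{\delta\mid n,\ \delta\in\EE\\ \delta\le\sqrt V}}\delta^{1/4}
\qquad(1\le n\le V^C).
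\end{equation}
To prove \eqref{core}, let $\kappa_1$ be the part of $\kappa(n)$ composed of primes up to
$V^{1/8}$. Then $\tau(\kappa(n))\ll\tau(\kappa_1)$. If $\kappa_1\le\sqrt V$, take
$\delta=\kappa_1$. If not, we can build up $\kappa_1$ inside $\EE$ by factors $p$ or $p^2$.
This gives a divisor $\delta\in\EE$ in $(V^{1/4},V^{1/2}]$, while
$\tau(n)^k\ll V^{1/16}$. The case $i=2$ now follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:rest}
Suppose that $\|f(n)\|\ll\Theta_i(n)^C$, and let $\ell$ be as in
Lemma~\ref{lem:visible}. Let $m_0\ge1$ have no prime factor up to $e^{3S}$. Let
$1\le u_0\le m_0$ satisfy $m_0\mid\ell(u_0)$, and let $V\ge W^3m_0$. Then, for each integer
$k\ge1$,
\[
\Av_V\|\Sigma^*(u_0+m_0v)\|^k\ll_k e^{-c_0kS}\LL_i^{O_k(1)} .
\]
If $m_0=1$, the same bound holds with $\Sigma$ in place of $\Sigma^*$.
\end{lemma}

\begin{proof}
An argument $x/d+h$ becomes $Av+A'$, with $A=W^2m_0/d\le V$ and $|A'|\le V+|h|$. Write
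$\gcd(A,A')=g_1g_2$, where $g_1\mid W^2$ and $g_2\mid m_0$. Since $p^{2S}\mid x/d$ and
$p^{8S}\parallel W^2$ for $p\le S$, we have $g_1\mid h^4$.

The integer $g_2$ divides both $x+dh$ and $x+m_*t_0$. So it divides $dh-m_*t_0$, which is
nonzero for the terms of $\Sigma^*$. If $g_2>1$, then $e^{3S}<g_2\le e^S(|h|+O(S))$, and
hence $|h|>e^S$ and $g_2\le|h|^3$. In every case $\gcd(A,A')\le|h|^7$.

For the arguments $sx/W$ and $s(x/m+1)$, the same reasoning shows that the greatest common
divisor of the coefficients is $s$. Now apply Lemma~\ref{lem:moment}, Minkowski's
inequality and \eqref{small}. If $m_0=1$, then $g_2=1$ for all terms of $\Sigma$.
\end{proof}

Put $\Gamma:=(\Z/q\Z)^\times$. For $a\in\Gamma$, let $b_a$ be the common value of $\ff(p)$
for $p\equiv a\pmod q$. Let $\omega_a(n)$ be the number of such primes with $p\parallel n$.
Then
\begin{equation}\label{factor}
\ff(n)=\ff(\kappa(n))\prod_{a\in\Gamma}b_a^{\omega_a(n)} .
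\end{equation}
We have $b_aM\subset M$, because $b_a\ff(n)=\ff(pn)$ for a suitable prime $p$. Let
$\mathcal B$ be the monoid generated by the $b_a$, and put
\[
M_0:=\{y\in M:\Lambda(by)=0\text{ for all }b\in\mathcal B\},\qquad E:=(M/M_0)\otimes\C .
\]
The $b_a$ act as commuting operators on the lattice $M/M_0$ and on $E$. Each $\sigma$ gives
a linear form $\Lambda^\sigma$ on $E$. Finitely many of the maps $y\mapsto\Lambda(by)$
embed $M/M_0$ into a power of $\OO$. Tensoring with $\C$, we find that for $y\in E$
\begin{equation}\label{separate}
\Lambda^\sigma(by)=0\text{ for all $\sigma$ and all }b\in\mathcal B
\quad\Longrightarrow\quad y=0 .
\end{equation}
We keep the notation $\ff(n)$ for the image of $\ff(n)$ in $E$. There are two cases,
according to the growth of the powers of the operators $b_a$.

\subsection{The case where some $b_a$ has unbounded powers}\label{subsec:unbounded}

This case cannot occur.

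\begin{lemma}\label{lem:bounded}
The powers of each $b_a$ are bounded as operators on $E$.
\end{lemma}

\begin{proof}
Otherwise, one of the following holds.
\begin{enumerate}
\item[(I)] Some $b_a$ has an eigenvalue of modulus greater than $1$.
\item[(II)] Condition (I) fails, and some $b_a$ has a Jordan block of size at least $2$ for
an eigenvalue of modulus $1$.
\end{enumerate}
In case (I) we use the bound $\|f(n)\|\ll\Theta_1(n)^C$. In case (II), \eqref{factor} gives
$\|f(n)\|\ll\Theta_2(n)^C$.

Take such an $a$ and put $b:=b_a^{\varphi(q)}$. Let $\rho$ be the corresponding eigenvalue
of $b$. Let $\nu+1$ be the size of the largest Jordan block of $b$ for $\rho$, and let
$\pi$ be the projection onto the generalized eigenspace. Thus $|\rho|>1$ in case (I), while
$|\rho|=1$ and $\nu\ge1$ in case (II). The operator $\mathcal N:=(b/\rho-1)^\nu\pi$ is
nonzero and commutes with $\mathcal B$, and the $\ff(s)$ span $E$. By \eqref{separate},
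there is a $\sigma$ for which
\[
\psi(s):=\Lambda^\sigma(\mathcal N\ff(s))
\]
is not identically zero. Apply Lemma~\ref{lem:visible} to $\sigma$, $\psi$ and the residue
class $1$. We shall find $u$ with $0<\|\Sigma(u)\|<1$.

\medskip\noindent
\textit{First step.} Put $Z_j:=\sum_s\gamma_s\Lambda(b^j\ff(s))\in K_\R$ and $r:=\dim E$.
The sequence $Z_j$ satisfies the recurrence given by the characteristic polynomial of $b$
on $M/M_0$. So there is a constant $C_2\ge1$ with
\begin{equation}\label{step}
\|Z_j\|\le C_2\max_{1\le i\le r}\|Z_{j-i}\|\qquad(j\ge r).
\end{equation}
Also $\|Z_j\|\ll e^{-c_0S}$ for $0\le j<r$, by \eqref{visible}.

Let $y:=\sum_s\gamma_s^\sigma\ff(s)\in E$, so that $Z_j^\sigma=\Lambda^\sigma(b^jy)$. Then
\[
\Lambda^\sigma(b^j\pi y)=P(j)\rho^j,\qquad
P(j):=\sum_{i=0}^{\nu}\binom ji\Lambda^\sigma\bigl((b/\rho-1)^i\pi y\bigr).
\]
Since $\pi$ is a fixed polynomial in $b$ of degree less than $r$, we have
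$|P(j)\rho^j|\ll\max_{0\le i<r}\|Z_{j+i}\|$. The $\nu$th difference of $P$ at the points
$J,2J,\dots,(\nu+1)J$ equals $J^\nu\sum_s\gamma_s^\sigma\psi(s)$. Thus \eqref{visible}
gives, for every integer $J\ge1$,
\[
\max_{j\le(\nu+1)J+r}\|Z_j\|\gg e^{-C_0S}J^\nu|\rho|^J .
\]
Put $\eta:=1/(2C_2)$, and from now on let $j$ be the least index with $\|Z_j\|\ge\eta$.
Then $j\ge r\ge1$. Moreover $j\ll S$ in case (I), and $j\le e^{2C_0S}$ in case (II).
By \eqref{step},
\begin{equation}\label{window}
\eta\le\|Z_j\|\le1/2 .
\end{equation}

\medskip\noindent
\textit{Second step.} Let $m_0$ be the product of the first $j\varphi(q)-1$ primes greater
than $e^{3S}$ in the class $a$ modulo $q$. Then $\log m_0\ll jS$. Choose $1\le u_0\le m_0$
with $m_0\mid\ell(u_0)$, and put $u:=u_0+m_0v$. We have
\[
\ell(u)=m_0(Av+A'),\qquad A=W^2/m_*,\qquad 0<A'\le2A,\qquad\gcd(A,A')=1 .
\]
In case (I), choose $V$ with $\log V\asymp e^{\varepsilon S}$, where $\varepsilon>0$ is a
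small constant. In case (II), choose $V$ with $\log V\asymp e^{3C_0S}$. In both cases
$V\ge W^3m_0$.

By Page's theorem \cite[Chapter~11]{MV}, for some absolute constant $c>0$,
\[
\sum_{\substack{p\le X\\ p\equiv A'\ (\mathrm{mod}\ A)}}\log p
=\frac{X}{\varphi(A)}+O\Bigl(\frac{X^{\beta_1}}{\varphi(A)}+Xe^{-c\sqrt{\log X}}\Bigr).
\]
The term $X^{\beta_1}$ occurs only if the $L$-function of a real character modulo $A$ has
an exceptional zero $\beta_1$. Since $A$ is $S$-smooth, the conductor of that character is
at most $4\prod_{p\le S}p\le4^{S+1}$. Siegel's theorem therefore gives
$1-\beta_1\ge e^{-o(S)}$. Also $\log A\ll S^2$. So both error terms are $o(X/\varphi(A))$
for $X\ge V$.

Consequently $Av+A'$ is prime for at least $V/(2\log V)$ of the integers $v\in(V,2V]$. Such
a prime exceeds $m_0$. It lies in the class $a$, because $\ell(u)\equiv1$ and
$am_0\equiv1\pmod q$. Hence $\ff(\ell(u))=b^j$, and for these $v$ we have
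\begin{equation}\label{split}
\Sigma(u)=Z_j+\Sigma^*(u).
\end{equation}

\medskip\noindent
\textit{Third step.} We bound the proportion of $v\in(V,2V]$ with $\|\Sigma^*(u)\|\ge\eta$
by Lemma~\ref{lem:rest}. In case (I), the choice $k=1$ gives
$O(e^{-c_0S+O(\varepsilon S)})$. In case (II), any fixed $k$ gives
$O_k(e^{-c_0kS}S^{O_k(1)})$. For small $\varepsilon$, respectively large $k$, the
proportion is $o(1/\log V)$. So some $v$ satisfies both \eqref{split} and
$\|\Sigma^*(u)\|<\eta$. By \eqref{window} we get $0<\|\Sigma(u)\|<1$. This contradicts
Lemma~\ref{lem:form} and \eqref{liouville}.
\end{proof}

\subsection{The case where every $b_a$ has bounded powers}\label{subsec:bounded}

By Lemma~\ref{lem:bounded} and \eqref{factor}, we now have
\begin{equation}\label{theta3}
\|f(n)\|\ll\tau(\kappa(n))^C .
\end{equation}
The $b_a$ preserve a lattice, so their powers take finitely many values. Hence there is
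$T\ge1$ with $b_a^{2T}=b_a^T$ on $E$ for all $a$. Call $n$ \emph{generic} if
$\omega_a(n)\ge T$ for all $a\in\Gamma$. The series $\sum1/p$ diverges in each reduced
class modulo $q$. By the Chinese remainder theorem, a fixed linear polynomial with positive
leading coefficient therefore takes generic values on a set of density one.

The image of the idempotent $\prod_ab_a^T$ is a direct sum of spaces $E_\zeta$. Here
$\zeta$ runs through all maps from $\Gamma$ to the $T$th roots of unity, and $b_a$ acts on
$E_\zeta$ as $\zeta(a)$. Let $\pi_\zeta$ be the projection onto $E_\zeta$ which commutes
with the $b_a$. Let $g_\zeta$ be the completely multiplicative function with
$g_\zeta(p)=\zeta(p\bmod q)$ for $p\nmid q$ and $g_\zeta(p)=1$ for $p\mid q$. Fix $\sigma$
and put $f_\zeta(n):=\Lambda^\sigma(\pi_\zeta\ff(n))$. Then
\begin{align}
f(n)^\sigma&=\sum_\zeta f_\zeta(n)&&\text{if $n$ is generic},\label{spectral}\\
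f_\zeta(nm)&=f_\zeta(n)g_\zeta(m)&&\text{if $m$ is squarefree and prime to $nq$}.
\label{eigen}
\end{align}

We need the following theorem of Tao \cite[Corollary~1.5]{Tao}. Write
\[
\mathbf M(\phi):=\lim_{U\to\infty}\frac1{\log U}\sum_{u\le U}\frac{\phi(u)}u,\qquad
\mathbb D(g,g';X)^2:=\sum_{p\le X}\frac{1-\operatorname{Re}g(p)\overline{g'(p)}}{p}.
\]
Let $g,g'$ be multiplicative functions of modulus at most $1$. Suppose that
\begin{equation}\label{nonpret}
\inf_{|t|\le CX}\mathbb D(g,\chi(n)n^{it};X)\to\infty\qquad(X\to\infty)
\end{equation}
for every Dirichlet character $\chi$ and every $C\ge1$. Then
$\mathbf M\bigl(g(\ell(u))g'(\ell'(u))\bigr)=0$ for any two nonproportional linear
polynomials $\ell,\ell'\in\Z[u]$ with positive leading coefficients.

If $\zeta$ is not a character of $\Gamma$, then $g=\mu^2g_\zeta$ satisfies \eqref{nonpret}.
Indeed, suppose that $\mathbb D(g_\zeta,\chi(n)n^{it};X)=O(1)$ along a sequence
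$X\to\infty$, with $t\ll X$. Choose $N\ge1$ with $(g_\zeta\overline\chi)(p)^N=1$ for all
large $p$. The triangle inequality for $\mathbb D$ gives $\mathbb D(1,n^{iNt};X)=O(1)$. So
the Riemann zeta function has modulus $\gg\log X$ at $1+1/\log X+iNt$. By the
Vinogradov--Korobov bound, this modulus is $O(1/|t|+(\log X)^{2/3})$. Hence $t\ll1/\log X$,
and then $\mathbb D(g_\zeta,\chi;X)=O(1)$. By Dirichlet's theorem, $\zeta(n)=\chi(n)$ for
all $n$ prime to both moduli. Thus $\zeta$ is a character.

\begin{lemma}\label{lem:char}
If $\zeta$ is not a character of $\Gamma$, then $f_\zeta=0$.
\end{lemma}

\begin{proof}
Suppose that $f_\zeta\ne0$, and let $\chi$ run through the characters of $\Gamma$. By
Fourier inversion, $\psi:=\sum_\chi\chi(a)f_{\zeta\chi}$ is nonzero for some $a\in\Gamma$.
Apply Lemma~\ref{lem:visible} to $\sigma$, $a$, $\psi$, and put
\[
\phi(u):=\mu^2(\ell(u))\,\overline{g_\zeta(\ell(u))}.
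\]
With $S$ fixed, we compute $\mathbf M(\phi\,\Sigma^\sigma)$. This may be done term by term,
by \eqref{small} and the bounds in the proof of Lemma~\ref{lem:rest}. Sets of density zero
may be ignored, since Lemma~\ref{lem:moment} bounds the second moments.

Let $\ell'$ be an argument occurring in $\Sigma^*$. By \eqref{spectral} and \eqref{eigen},
for almost all $u$ we have
\[
f(\ell'(u))^\sigma=\sum_{\zeta'}c_{\zeta'}\bigl(\kappa(\ell'(u))\bigr)\,g_{\zeta'}(\ell'(u)),
\qquad c_{\zeta'}(\kappa):=f_{\zeta'}(\kappa)\overline{g_{\zeta'}(\kappa)}\ll\tau(\kappa)^C .
\]
Replace $\kappa(\ell'(u))$ by its divisor $\kappa(\gcd(\ell'(u),z!))$, which is periodic in
$u$. The two agree unless $\kappa(\ell'(u))\nmid z!$. The upper density of such $u$ tends
to $0$ as $z\to\infty$. By Lemma~\ref{lem:moment}, so does the mean error. On each residue
class of $u$ modulo $z!$ we can apply Tao's theorem. Hence the term with argument $\ell'$
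contributes $0$.

For the argument $s\ell$, we have for almost all $u$
\[
\phi(u)f(s\ell(u))^\sigma=\sum_{\zeta'}f_{\zeta'}(s)\,\mu^2(\ell(u))\,g_{\zeta'/\zeta}(\ell(u)).
\]
If $\zeta'/\zeta$ is not a character, the summand has mean $0$, by Tao's theorem with
$g'=1$. If $\zeta'/\zeta=\chi$, then $g_\chi(\ell(u))=\chi(a)$. The mean of
$\mu^2(\ell(u))$ is $\prod_{p>S}(1-p^{-2})>1/2$. Therefore, by \eqref{visible},
\begin{equation}\label{corr}
|\mathbf M(\phi\,\Sigma^\sigma)|\ge\frac12\Bigl|\sum_s\gamma_s^\sigma\psi(s)\Bigr|
\ge\frac12e^{-C_0S}.
\end{equation}

On the other hand, $\Sigma(u)\in\OO$, so $\|\Sigma(u)\|\le\|\Sigma(u)\|^k$ for all $k\ge1$.
Lemma~\ref{lem:rest} with $m_0=1$ and $i=3$ now gives
$|\mathbf M(\phi\,\Sigma^\sigma)|\ll_k e^{-c_0kS}$. For $k>C_0/c_0$ and large $S$, this
contradicts \eqref{corr}.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:3}

We keep the notation of Section~\ref{sec:2}. Apply Lemma~\ref{lem:char} for every $\sigma$.
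Together with \eqref{spectral} and \eqref{eigen}, it shows that
$f(n)=\Phi(\kappa(n),n/\kappa(n))$ for generic $n$, where
\begin{equation}\label{Phi}
\Phi(\kappa,a)^\sigma:=\sum_\chi\chi(a)\Lambda^\sigma(\pi_\chi\ff(\kappa))
\qquad(\kappa\in\EE,\ a\in\Gamma).
\end{equation}
Every pair $(\kappa,a)$ arises from a generic integer. So $\Phi(\kappa,a)\in\OO$ and
$\|\Phi(\kappa,a)\|\ll\tau(\kappa)^C$.

\begin{prop}\label{prop:1}
On the generic integers, $f$ agrees with a function $\Psi:\N\to\OO$ which is periodic
modulo a power of $q$.
\end{prop}

\begin{proof}
\textit{First step.} Give $\widehat\Z=\prod_p\Z_p$ its Haar probability measure. For almost
all $y\in\widehat\Z$, the product defining $\kappa(y)$ is finite and $y/\kappa(y)$ is a
unit modulo $q$. Put $\Phi(y):=\Phi(\kappa(y),y/\kappa(y))$. All moments of
$\tau(\kappa(y))$ are finite.

Let $n$ be uniformly distributed on the integers in $(V,2V]$, and let $V\to\infty$. For
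each $H$, the vector $(f(n+h))_{|h|\le H}$ converges in distribution to
$(\Phi(y+h))_{|h|\le H}$. This follows from the truncation of $\kappa$ used in
Lemma~\ref{lem:char}, since almost all integers are generic. By Lemma~\ref{lem:moment}, the
terms of $R(n)$ with $|h|>H$ have total mean norm $O(\theta^{H/2})$. The same is true for
$\sum_hG(h)\Phi(y+h)$. Hence $R(n)$ converges in distribution to this sum. Since $\OO$ is
closed, \eqref{tail} and translation invariance give
\begin{equation}\label{profinite}
\sum_{h\in\Z}G(h+j)\Phi(y+h)\in\OO\qquad\text{for almost all $y$ and all }j\in\Z .
\end{equation}

\medskip\noindent
\textit{Second step.} Let $p$ be a prime, and write $q=p^rq'$ with $p\nmid q'$. Let
$\kappa\in\EE$ be prime to $p$, and let $a,a'\in\Gamma$. We prove two identities.
\begin{enumerate}
\item[(A)] If $r=0$ and $k\ge2$, then $\Phi(\kappa p^k,a)=\Phi(\kappa,ap^k)$.
\item[(B)] If $r\ge1$ and $a\equiv pa'\pmod{q'}$, then
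$\Phi(\kappa p^k,a)=\Phi(\kappa p^{k+1},a')$ for all $k\ge k_0$, where $k_0$ depends only
on $f$ and $\alpha$.
\end{enumerate}
Fix $\kappa$ for the moment, and let $\Delta$ be the difference of the two sides. In (A),
$\Delta$ depends on $p$ only through $p\bmod q$, by $(H_1)$ and \eqref{Phi}. So we may fix
$k$ and assume that $N:=p$ is large. In (B), we assume that $N:=p^{k-r}$ is large.

Choose random elements $y,y'\in\widehat\Z$ as follows. Their components at the primes other
than $p$ are equal. They follow the Haar measure, conditioned on the event that they
contribute exactly $\kappa$ to $\kappa(y)$ and that $y/\kappa\equiv ap^k\pmod{q'}$. This
event has probability $\gg_\kappa1$. The components at $p$ are independent of the others.
They are uniformly distributed on the following sets:
\begin{align*}
&y_p\in p^k\Z_p^\times,&&y_p'\in p\Z_p^\times&&\text{in case (A)},\\
&y_p\in\kappa p^k(a+q\Z_p),&&y_p'\in\kappa p^{k+1}(a'+q\Z_p)&&\text{in case (B)}.
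\end{align*}
Then $\Phi(y)-\Phi(y')=\Delta$. For $0<|h|<N$, the numbers $y_p+h$ and $y_p'+h$ have the
same valuation, and their unit parts agree modulo $p^r$. Thus $\Phi(y+h)=\Phi(y'+h)$ for
these $h$. For every $h$, the valuation of $y_p+h$ or of $y_p'+h$ exceeds $k+r+1+i$ with
probability $O(2^{-i})$. So $\|\Phi(y+h)\|$ and $\|\Phi(y'+h)\|$ have expectation
$O_\kappa(k^C)$, uniformly in $h$.

The laws of $y$ and $y'$ are absolutely continuous, so both satisfy \eqref{profinite}
almost surely. Take $j:=\lceil\sqrt N\,\rceil$ and subtract. We obtain an element of $\OO$
of the form
\[
G(j)\Delta+O_\kappa\bigl(k^C\theta^{N-j}\bigr).
\]
If $\Delta\ne0$, then \eqref{liouville} gives
\[
k^{-C}|\alpha|^{-j}\ll_\kappa\|G(j)\Delta\|\ll_\kappa k^C|\alpha|^{-j}.
\]
For large $N$, our element would then have norm $\|\cdot\|$ strictly between $0$ and $1$.
Hence $\Delta=0$.

This proves (A), and it proves (B) with $k_0$ depending on $\kappa$. By \eqref{Phi}, both
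sides of (B) are linear in $\ff(\kappa)$. The group generated by the $\ff(\kappa)$ with
$\kappa\in\EE$ and $p\nmid\kappa$ is generated by finitely many of them. So one value of
$k_0$ serves for all $\kappa$.

\medskip\noindent
\textit{Third step.} Let $n_q$ be the part of $n$ composed of the primes dividing $q$.
Repeated use of (A) gives $f(n)=\Psi(n):=\Phi(n_q,n/n_q)$ for generic $n$. The same formula
defines $\Psi$ on $\prod_{p\mid q}(\Z_p\setminus\{0\})$. By (B), for $k\ge k_0$ the value
$\Phi(\kappa p^k,a)$ depends only on $\kappa$ and on $ap^k\bmod q'$. Hence $\Psi$ does not
change when the component at $p$ moves within its class modulo $p^{k_0+r}$. So $\Psi$ has
period $q^{k_0+1}$.
\end{proof}

It remains to treat the integers which are not generic.

\begin{proof}[Proof of Theorem~\ref{thm:1}]
If $f$ is eventually periodic, then clearly $\sum f(n)\alpha^{-n}\in K$. Since the
admissible functions form a vector space, it suffices to prove the converse for a single
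admissible function $f$.

Subtract the function $\Psi$ of Proposition~\ref{prop:1} from $f$ and clear denominators.
The new function, still called $f$, is admissible with a modulus $q_1$ which is a power of
$q$. It satisfies \eqref{tail} and \eqref{theta3}, and it vanishes on the generic integers.
We show that it has finite support.

Suppose first that $f(n_0)\ne0$ for some $n_0=mp_0^k$, where $p_0$ is a prime not dividing
$qm$ and $k\ge1$. Choose such an integer with $k$ minimal. Let $p$ be a uniformly chosen
prime in $(V,2V]$ with $p\equiv p_0\pmod{q_1}$, and put $n:=mp^k$. Then $f(n)=f(n_0)$ for
large $V$.

Fix $h\ne0$. We claim that $f(n+h)=0$ with probability tending to $1$ as $V\to\infty$. Let
$l\nmid qmhk$ be a prime modulo which $mX^k+h$ has a root. This root is simple and nonzero.
By the prime number theorem for progressions, the event $l\parallel n+h$ has limiting
probability at least $1/l$. These events are independent in the limit for distinct $l$. If
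$k=1$, all large primes $l$ qualify, so $n+h$ is generic with probability tending to $1$.
If $k\ge2$, the sum of $1/l$ over the qualifying primes diverges, by the prime ideal
theorem. So, with probability tending to $1$, some prime $l\nmid q$ satisfies
$l\parallel n+h$. Then $f(n+h)=0$ by the minimality of $k$. This proves the claim.

Next, the expectation of $\|f(n+h)\|$ is $O(1+|h|)$, uniformly in $V$ and $h$. For
$|h|\ge V$ this follows from the divisor bound. For $|h|<V$, use \eqref{theta3} and
\eqref{core}. The congruence $mX^k+h\equiv0\pmod\delta$ has at most
$2mk^{\omega(\delta)}\ll\delta^{1/10}$ solutions prime to $\delta$. By the
Brun--Titchmarsh inequality, the expectation is therefore
\[
\ll\sum_{\delta\in\EE}\frac{\delta^{1/4+1/10}}{\varphi(\delta)}\ll1 .
\]
It follows that, for each fixed $j\ge1$,
\[
R(n-j)=\sum_{h\in\Z}G(h+j)f(n+h)
\]
converges in probability to $G(j)f(n_0)$. For large $j$ we have $0<\|G(j)f(n_0)\|<1$. This
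contradicts \eqref{tail} and \eqref{liouville}.

Thus $f$ is supported on the integers composed of primes dividing $q$. By a theorem of
Tijdeman \cite{Tij}, any two such integers $n'>n\ge3$ satisfy $n'-n>n/(\log n)^C$. Suppose
that $f(n)\ne0$ for arbitrarily large $n$, and put $j:=\lceil\log n\rceil$. Then
\[
R(n-j)=G(j)f(n)+O\bigl(n\theta^{\sqrt n}\bigr).
\]
By \eqref{theta3} and \eqref{liouville},
\[
(\log n)^{-C}|\alpha|^{-j}\ll\|G(j)f(n)\|\ll(\log n)^C|\alpha|^{-j}.
\]
Hence $0<\|R(n-j)\|<1$ for large $n$, which is again impossible. So $f$ has finite support,
and the original function is eventually periodic.
\end{proof}

\end{document}
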